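\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dd}{\,\mathrm d}
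\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\Dt}{\mathrm D_t}
\newcommand{\Dj}{\dot\Delta_j}
\newcommand{\Vl}{V^{\mathrm{lin}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Global stability for 2D3C Boussinesq]{Global stability and sharp timescales for the 2D3C rotating stratified Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider perturbations of size $\eps$, with zero potential vorticity, of a rotating and linearly stratified inviscid fluid at rest, in the two-dimensional, three-component Boussinesq model. Let $N$ be the Brunt--V\"ais\"al\"a frequency and $f$ the Coriolis parameter, with $|N|\neq|f|$. For $\frac12<|N/f|<2$ we prove that smooth localized perturbations exist for all time, decay at the linear rate and scatter. Without any localization, they remain of size $\eps$ up to times of order $\eps^{-2\cdot2}=\eps^{-4}$. For arbitrary $N/f$ and localized data we reach times of order $\eps^{-2}$, and we show that this is optimal if $|N/f|\notin[\frac12,2]$. The timescales known previously were $\eps^{-2}$ in the first regime and $\eps^{-4/3}$ in general.
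\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Rotation and stable stratification together support inertia-gravity waves. A basic model for their interaction, used in the study of wave turbulence \cite{XB}, describes Boussinesq flows that do not depend on the horizontal coordinate $x_2$:
\begin{equation}\label{eq:2D3C}
\begin{cases}
\de_tu+(u\cdot\nabla)u+fe_3\times u+\nabla\pi=be_3,\\
\de_tb+u\cdot\nabla b+N^2u_3=0,\\
\nabla\cdot u=0.
\end{cases}\tag{2D3C}
\end{equation}
The velocity $u=(u_1,u_2,u_3)$, the buoyancy perturbation $b$ and the pressure $\pi$ are functions of $t$ and $x=(x_1,x_3)\in\R^2$, and $N,f$ are nonzero constants. We write $V$ for $(u,|N|^{-1}b)$. The potential vorticity
\[
q=N^2f\de_1u_2+f^2\de_3b+fJ(u_2,b),\qquad J(g,h):=\de_1g\,\de_3h-\de_3g\,\de_1h,
\]
is transported by the flow. We call a datum $V_0$ \emph{well-prepared} if it is divergence free and $q(0)=0$.

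Del Zotto, Melzi and Xiang \cite[Theorems 1.1 and 1.2]{DMX} proved that, for $N^2\ne f^2$, well-prepared data of size $\eps$ in $H^s\cap\dot B^3_{1,1}$ give solutions with
\begin{equation}\label{eq:stab}
V\in C([0,T_\eps];H^s),\qquad \sup_{t\in[0,T_\eps]}\norm{V(t)}_{H^s}\le\sqrt{\tfrac32}\,\eps .
\end{equation}
They obtain $T_\eps\sim\eps^{-4/3}$ for $s>4$, and $T_\eps\sim\eps^{-2}$ for $s>5$ in the non-resonant regime
\begin{equation}\label{eq:NR}
\max\{|N|,|f|\}<2\min\{|N|,|f|\}.
\end{equation}
We improve both timescales. In the statements below $N^2\neq f^2$, and $\eps_0,c_0,C$ are positive constants depending only on $N,f,s$. The first result needs no further condition on the parameters.

\begin{theorem}\label{thm:generic}
Let $s\ge4$. If $V_0$ is well-prepared and $\norm{V_0}_{H^s}+\norm{V_0}_{W^{8,1}}\le\eps\le\eps_0$, then \eqref{eq:stab} holds with $T_\eps=c_0\eps^{-2}$.
\end{theorem}

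Our main result is that in the non-resonant regime the rest state is globally stable.

\begin{theorem}\label{thm:global}
Assume \eqref{eq:NR} and let $s\ge100$. If $V_0$ is well-prepared and
\[
\norm{V_0}_{H^s}+\norm{V_0}_{W^{5,1}}+\norm{x\cdot\nabla V_0}_{L^2}\le\eps\le\eps_0,
\]
then \eqref{eq:2D3C} has a unique global solution $V\in C([0,\infty);H^s)$. For all $t\ge0$,
\begin{gather}
\norm{V(t)}_{H^{s-1}}\le\sqrt{\tfrac32}\,\eps,\qquad \norm{V(t)}_{W^{2,\infty}}\le C\eps(1+t)^{-\frac12},\label{eq:main1}\\
\norm{V(t)}_{H^s}+\norm{x\cdot\nabla V(t)}_{L^2}\le C\eps(1+t)^{C\eps^2}.\label{eq:main2}
\end{gather}
Moreover, there is a solution $V^\infty$ of the linearized system such that $\norm{V(t)-V^\infty(t)}_{H^{s-1}}\to0$ as $t\to\infty$.
\end{theorem}

In the same regime, the timescale $\eps^{-2}$ can be passed without any localization.

\begin{theorem}\label{thm:four}
Assume \eqref{eq:NR} and let $s>5$. If $V_0$ is well-prepared and $\norm{V_0}_{H^s}\le\eps\le\eps_0$, then \eqref{eq:stab} holds with $T_\eps=c_0\eps^{-4}$.
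\end{theorem}

Finally, neither the exponent in Theorem~\ref{thm:generic} nor the factor $2$ in \eqref{eq:NR} can be increased.

\begin{theorem}\label{thm:growth}
Assume $\max\{|N|,|f|\}>2\min\{|N|,|f|\}$ and let $s>8$. For every $L\ge1$ and every $\eps>0$ small enough in terms of $L,N,f,s$, there is a well-prepared Schwartz datum with
\begin{equation}\label{eq:growthdata}
\norm{V_0}_{H^s}+\norm{V_0}_{W^{8,1}}+\norm{x\cdot\nabla V_0}_{L^2}\le\eps
\end{equation}
whose solution exists on $[0,L\eps^{-2}]$ and satisfies $\norm{V(L\eps^{-2})}_{H^s}\ge c_0\e^{c_0\sqrt L}\eps$.
\end{theorem}

\subsection{About the statements}

\paragraph{\emph{Well-prepared data.}}
The condition $q=0$ says that $x\mapsto(x_1+f^{-1}u_2,\,x_3+N^{-2}b)$ preserves area. Data for Theorem~\ref{thm:global} are therefore obtained from a small divergence-free test field $(u_1,u_3)$ and the time-one flow of a second such field. Unlike \cite{DMX}, we do not discuss small nonzero $q$.

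\paragraph{\emph{Parameter dependence.}}
Since $(1+L\eps^{-2})^{C\eps^2}\to1$ as $\eps\to0$, Theorem~\ref{thm:growth} shows that \eqref{eq:main2} fails for $|N/f|\notin[\frac12,2]$. It concerns growth of the norm and does not assert blow-up. We leave open whether the timescale $\eps^{-2}$ can be passed when $|N/f|\in\{\frac12,2\}$. For $N^2=f^2$ there is no dispersion, but Proposition~\ref{prop:energy} still holds and gives \eqref{eq:stab} with $T_\eps\sim\eps^{-2}$ for well-prepared data in $H^s$, $s>3$.

\paragraph{\emph{Regularity and localization.}}
Theorem~\ref{thm:four} has weaker hypotheses and a stronger conclusion than \cite[Theorem 1.2]{DMX}. Theorems~\ref{thm:generic} and~\ref{thm:global} ask more of the data than \cite{DMX} does. We have not tried to optimize their regularity indices.

\paragraph{\emph{Related results.}}
For the two-dimensional Boussinesq system without rotation, the timescale $\eps^{-4/3}$ is due to Elgindi and Widmayer \cite{EW}, and $\eps^{-2}$ to Jurja and Widmayer \cite{JW}. Theorem~\ref{thm:generic} is an analogue of the latter result, with a different proof. Global stability by dispersion is known for the $\beta$-plane equation \cite{PW} and for axisymmetric rotating Euler flows \cite{GPW}, where linear waves decay like $t^{-1}$. We know of no earlier global stability result for \eqref{eq:2D3C}, where the rate is only $t^{-1/2}$.

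The mechanism behind Theorem~\ref{thm:growth} is the parametric subharmonic instability, see \cite{DJOV}. Rigorous instability results for plane internal waves without rotation are in \cite{BMP,BFM}. In our case the primary wave is localized and decays.

\subsection{About the proofs}
The rate $t^{-1/2}$ is sharp \cite{DMX}, but it is attained only in thin neighbourhoods of the coordinate axes (Lemma~\ref{lem:kernel}). As a result, linear waves decay like $t^{-3/8}$ in $L^4$, where interpolation would give $t^{-1/4}$. Comparing the solution with the linear one then proves Theorem~\ref{thm:generic}.

Under \eqref{eq:NR}, the normal form method \cite{Shatah} is applied in \cite{DMX} to the dispersive estimate. We apply it to the energy as well, following the modified energy method \cite{HITW}. The growth of Sobolev norms is then governed by the \emph{square} of the amplitude. With Strichartz estimates this gives Theorem~\ref{thm:four}. The same combination appears in \cite{Zheng} for water waves and in \cite{HIT}, with lifespan $\eps^{-4}$, for Klein--Gordon equations. To divide by the phase we use throughout the Laplace representation from \cite[Section 5]{DMX}.

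For Theorem~\ref{thm:global}, the cubic remainder of the normal form must be integrable in space and time. This fails logarithmically if one uses only the size of linear waves. However, the quadratic terms are Jacobians, and
\begin{equation}\label{eq:null}
|J(g,h)|\le|x|^{-1}\big(|Sg||\nabla h|+|\nabla g||Sh|\big),\qquad S:=x\cdot\nabla,
\end{equation}
as one sees by computing $J$ in the polar frame. This is a null form bound in the manner of Klainerman \cite{Klainerman}. The scaling field $S$ and the null structure of Euler nonlinearities are also central in \cite{GPW,JW}, where they are exploited in frequency space. We control a single copy of $S$ in a Strichartz norm, and Lemma~\ref{lem:kernel} converts the weight $|x|^{-1}$ into additional decay.

Theorem~\ref{thm:growth} uses the short-wave method of \cite{FV,LH}. At a stagnation point it leads to an oscillator with resonant parametric forcing of size $\eps t^{-1/2}$.

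\subsection{Outline of the paper}
Sections~\ref{sec:linear} and~\ref{sec:nonlinear} contain the linear estimates and the structure of the nonlinearity. Theorem~\ref{thm:generic} is proved in Section~\ref{sec:generic}, Theorems~\ref{thm:global} and~\ref{thm:four} in Section~\ref{sec:NR}, and Theorem~\ref{thm:growth} in Section~\ref{sec:growth}. Product and commutator estimates are in Appendix~\ref{app}.

Implicit constants may depend on $N,f,s$. We set $\jb y=1+|y|$, $y^\perp=(-y_3,y_1)$ and $\cJ_s=(I-\Delta)^{s/2}$. The Littlewood--Paley blocks are $\Dj=\varphi(2^{-j}D)$, with $\varphi$ radial and supported in $\{\frac34\le|\xi|\le\frac83\}$. Amplitudes are measured by
\[
\norm g_{Z^r}:=\sum_{j\in\ZZ}\jb{2^j}^r\norm{\Dj g}_{L^\infty}.
\]
For $g\in L^2$ and integers $r\ge0$ we have $\norm g_{W^{r,\infty}}\lesssim\norm g_{Z^r}\lesssim\norm g_{H^{s_0}}$ if $s_0>r+1$.

\section{Linear dynamics}\label{sec:linear}

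Changing the signs of $f$ and $u_2$ if necessary, we assume $N,f>0$. We order the unknowns as $V=(U,\Theta)$, with $U=(u_1,u_3)$ and $\Theta=(\Theta_1,\Theta_3)=(u_2,b/N)$. With $G=\operatorname{diag}(f,N)$, the system becomes
\begin{equation}\label{eq:UT}
(\de_t+U\cdot\nabla)U+\nabla\pi=G\Theta,\qquad(\de_t+U\cdot\nabla)\Theta=-GU,\qquad\nabla\cdot U=0.
\end{equation}
Let $\PP$ act as the Leray projection on $U$ and as the identity on $\Theta$. Then
\begin{equation}\label{eq:V}
\de_tV=\cL V+\cQ(V,V),\qquad \cL=\PP\begin{pmatrix}0&G\\-G&0\end{pmatrix}\PP,\qquad\cQ(V,W)=-\PP(U\cdot\nabla W).
\end{equation}
Put $n=\xi^\perp/|\xi|$ and $\Omega(\xi)=|Gn|=|\xi|^{-1}(N^2\xi_1^2+f^2\xi_3^2)^{1/2}$. The vectors
\[
\tfrac1{\sqrt2}\big(n,\pm\I\Omega^{-1}Gn\big),\qquad\big(0,G^{-1}\xi/|G^{-1}\xi|\big)
\]
form an orthonormal basis of the range of $\PP(\xi)$. They are eigenvectors of $\cL(\xi)$ with eigenvalues $\pm\I\Omega$ and $0$. Let $\Pi_\pm,\Pi_0$ be the corresponding orthogonal projections, and $\Pi=\Pi_++\Pi_-$. These are multipliers of order zero in the sense of Appendix~\ref{app}. The group $\e^{t\cL}$ is unitary on every $H^r$, and $\e^{t\cL}\Pi=\sum_\pm\e^{\pm\I t\Omega(D)}\Pi_\pm$.

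\subsection{Linear dispersion}
Fix a radial $\tilde\varphi\in C_c^\infty(\R^2\setminus\{0\})$ equal to $1$ on the support of $\varphi$, and let $K_t$ be the inverse Fourier transform of $\tilde\varphi\,\e^{\I t\Omega}$. The next lemma refines the bound $|K_t|\lesssim\jb t^{-1/2}$ of \cite[Section 2]{DMX}, starting from the same polar representation.

\begin{lemma}\label{lem:kernel}
Let $d(x)=\min\{|x_1|,|x_3|\}$. Then
\[
|K_t(x)|\lesssim\min\big\{\jb t^{-\frac12}\jb{d(x)}^{-\frac12},\ \jb x^{-1}\big\}.
\]
\end{lemma}

\begin{proof}
Let $e_\theta=(\cos\theta,\sin\theta)$. Integrating first in $|\xi|$, we find
\[
K_t(x)=\int_0^{2\pi}\e^{\I t\Omega(\theta)}h(x\cdot e_\theta)\dd\theta
\]
with a fixed Schwartz function $h$. Since $\int_0^{2\pi}|h(x\cdot e_\theta)|\dd\theta\lesssim\jb x^{-1}$, the second bound holds, and so does the first if $|t|\le1$.

Let $|t|>1$. The function $\Omega'(\theta)=(f^2-N^2)\sin\theta\cos\theta/\Omega$ is analytic, and its zeros are simple and form the set $\frac\pi2\ZZ$. For an arc $I$, van der Corput's lemma \cite[Chapter VIII]{Stein} gives
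\[
\Big|\int_I\e^{\I t\Omega}a\dd\theta\Big|\lesssim\min\Big\{|t|^{-\frac12},\frac1{|t|\operatorname{dist}(I,\frac\pi2\ZZ)}\Big\}\big(\norm a_{L^\infty(I)}+\norm{a'}_{L^1(I)}\big).
\]
For $a=h(x\cdot e_\theta)$ the last factor is $\lesssim\jb{\inf_I|x\cdot e_\theta|}^{-1}$, because $x\cdot e_\theta$ is monotone on two half circles. This settles the case $d(x)\le1$.

If $d(x)>1$, set $\vartheta=d(x)/(2|x|)$. On the four arcs within distance $\vartheta$ of $\frac\pi2\ZZ$ we have $|x\cdot e_\theta|\ge d(x)/2$, so they contribute $O(|t|^{-1/2}d(x)^{-1})$. The other four arcs contribute at most a constant times
\[
\min\{(|t|\vartheta)^{-1},|x|^{-1}\}\le(|t|\vartheta|x|)^{-\frac12}\lesssim(|t|d(x))^{-\frac12}.\qedhere
\]
\end{proof}

For the rest of the paper we fix $p=\frac{25}8$, so that $\frac43<p'<2$, and define
\[
\norm g_M:=\sup_{y\in\R^2}\big\lVert|x-y|^{-1}g(x)\big\rVert_{L^{p'}_x}.
\]
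This norm is translation invariant, and $\norm{g(\lambda\,\cdot)}_M=\lambda^{2/p-1}\norm g_M$. H\"older's inequality gives $\norm g_M\lesssim\norm g_{L^\infty}+\norm g_{L^2}$. By Bernstein's inequality and scaling,
\begin{equation}\label{eq:bernM}
\norm{\Dj g}_M\lesssim2^{2j/p}\norm{\Dj g}_{L^2}.
\end{equation}

\begin{proposition}\label{prop:disp}
For $j\in\ZZ$ and $3<r\le\infty$,
\begin{align}
\norm{\Dj\e^{t\cL}\Pi g}_{L^r}&\lesssim2^{2j/r'}\jb t^{-\frac12+\frac1{2r}}\norm{\Dj g}_{L^1},\label{eq:Lr}\\
\norm{\Dj\e^{t\cL}\Pi g}_{M}&\lesssim2^{j(1+2/p)}\jb t^{-\frac12}\norm{\Dj g}_{L^1},\label{eq:M}\\
\norm{\Dj\e^{t\cL}\Pi g}_{L^4(\R;L^\infty)}&\lesssim2^j\norm{\Dj g}_{L^2}.\label{eq:Str}
\end{align}
The same bounds hold for $\e^{\pm\I t\Omega(D)}$ in place of $\e^{t\cL}\Pi$.
\end{proposition}

\begin{proof}
On the $j$-th block, $\e^{\I t\Omega(D)}$ is convolution with $2^{2j}K_t(2^j\cdot)$. For \eqref{eq:Lr} and \eqref{eq:M} it therefore suffices to estimate $K_t$. For $3<r<\infty$, Lemma~\ref{lem:kernel} gives
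\[
\norm{K_t}_{L^r}^r\lesssim\iint\min\big\{(\jb t\jb{x_1})^{-\frac12},|x_3|^{-1}\big\}^r\dd x_3\dd x_1\lesssim\int(\jb t\jb{x_1})^{\frac{1-r}2}\dd x_1\lesssim\jb t^{\frac{1-r}2}.
\]
It also gives
\[
\jb t^{p'/2}\norm{K_t}_M^{p'}\lesssim\sup_y\int_{\R^2}\frac{\dd x}{|x-y|^{p'}\jb{x_1}^{p'/2}}\lesssim\sup_{y_1}\int_\R\frac{\dd x_1}{|x_1-y_1|^{p'-1}\jb{x_1}^{p'/2}}.
\]
By rearrangement the last integral is largest at $y_1=0$, where it is finite since $\frac43<p'<2$. Finally, \eqref{eq:Str} follows from the case $r=\infty$ by the $TT^*$ argument, because convolution with $|t|^{-1/2}$ maps $L^{4/3}(\R)$ to $L^4(\R)$.
\end{proof}

Summing \eqref{eq:Str} over $j$ and using Minkowski's inequality, we see that if $Y=\Pi Y$ and $s_0>r+1$, then
\begin{equation}\label{eq:Str2}
\norm Y_{L^4(0,T;Z^r)}\lesssim\norm{Y(0)}_{H^{s_0}}+\norm{(\de_t-\cL)Y}_{L^1(0,T;H^{s_0})}.
\end{equation}

\section{Nonlinear dynamics}\label{sec:nonlinear}

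For a solution $V$ we write
\[
E_s(t)=\norm{V(t)}_{H^s},\qquad D(t)=\norm{V(t)}_{Z^2},\qquad Q=\cQ(V,V).
\]
Multilinear expressions are extended to complex fields without conjugation. Their arguments always lie in the range of $\PP$.

\subsection{Blow-up criterion}
For $s>2$, the classical energy method \cite{MB,KP} gives a unique maximal solution $V\in C([0,T^*);H^s)$, which depends continuously on the datum on compact subintervals. One has $\frac12\ddt E_s^2=\cT_s(V,V,V)$, where
\[
\cT_s(V^1,V^2,V^3):=-\int[\cJ_s,U^1\cdot\nabla]V^2\cdot\cJ_sV^3\dd x .
\]
The Kato--Ponce inequality \eqref{eq:KP} gives
\begin{equation}\label{eq:T}
|\cT_s(V^1,V^2,V^3)|\lesssim\big(\norm{\nabla V^1}_{L^\infty}\norm{V^2}_{H^s}+\norm{V^1}_{H^s}\norm{\nabla V^2}_{L^\infty}\big)\norm{V^3}_{H^s}.
\end{equation}
Hence, as in \cite[Proposition 3.1]{DMX},
\begin{equation}\label{eq:BKM}
E_s(t)\le E_s(0)\exp\Big(C\int_0^t\norm{\nabla V}_{L^\infty}\dd\tau\Big),
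\end{equation}
and the solution continues as long as the integral is finite.

\subsection{Potential vorticity and bilinear estimates}
By \eqref{eq:UT}, the map $\Psi=x+G^{-1}\Theta$ is transported by $U$; see \cite{XB,DMX}. Also $q=f^2N^2(\det\nabla\Psi-1)$. A well-prepared solution thus satisfies $\det\nabla\Psi=1$ at all times, that is,
\[
\nabla\cdot G^{-1}\Theta=-(fN)^{-1}J(\Theta_1,\Theta_3).
\]
This determines its non-dispersive component:
\begin{equation}\label{eq:slave}
\Pi_0V=\cR(V,V),\qquad\cR(V,V'):=\mu(D)J(\Theta_1,\Theta_3'),\qquad\mu(\xi)=\frac{\I}{fN}\Big(0,\frac{G^{-1}\xi}{|G^{-1}\xi|^2}\Big).
\end{equation}

\begin{lemma}\label{lem:bil}
For $r\ge1$ and $r_0\in\{-1,0\}$,
\begin{align}
\norm{\cQ(V,W)}_{H^{r-1}}+\norm{\cR(V,W)}_{H^r}&\lesssim\norm V_{Z^1}\norm W_{H^r}+\norm V_{H^r}\norm W_{Z^1},\label{eq:b1}\\
\norm{\cQ(V,W)}_{Z^1}+\norm{\nabla\cR(V,W)}_{Z^0}&\lesssim\norm V_{Z^2}\norm W_{Z^2},\label{eq:b2}\\
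\norm{\cQ(V,W)}_{H^{r_0-1}}+\norm{\cQ(W,V)}_{H^{r_0-1}}&\lesssim\norm V_{Z^1}\norm W_{H^{r_0}},\label{eq:b3}\\
\norm{\cQ(W,V)}_{L^2}+\norm{\cR(V,W)}_{L^2}+\norm{\cR(W,V)}_{L^2}&\lesssim\norm{\nabla V}_{L^\infty}\norm W_{L^2}.\label{eq:b4}
\end{align}
\end{lemma}

\begin{proof}
We have $\cQ(V,W)=-\PP\nabla\cdot(U\otimes W)$ and
\[
J(g,h)=\nabla\cdot(h\nabla^\perp g)=-\nabla\cdot(g\nabla^\perp h).
\]
Moreover $\mu(D)\nabla$ has order zero. This gives \eqref{eq:b4}. It also gives \eqref{eq:b3}, since $W^{1,\infty}$ functions are multipliers of $L^2$ and $H^{-1}$, and \eqref{eq:b2}, by \eqref{eq:prodZ}. For \eqref{eq:b1} we use \eqref{eq:tame} and the bound $\norm{\mu(D)J}_{H^r}\lesssim\norm{\mu(D)J}_{L^2}+\norm J_{H^{r-1}}$.
\end{proof}

We will also use the scaling symmetry: if $V$ is a well-prepared solution, then so is
\begin{equation}\label{eq:scaling}
V_\lambda(t,x)=\lambda^{-1}V(t,\lambda x),\qquad\lambda\ne0.
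\end{equation}

\section{Bootstrap in the generic regime}\label{sec:generic}

We compare $V$ with $\Vl=\e^{t\cL}\Pi V_0$. The parameter $L$ below is needed in Section~\ref{sec:growth}.

\begin{proposition}\label{prop:approx}
Let $V_0$ be well-prepared with $\norm{V_0}_{W^{8,1}}\le\eps$. Let $L\ge1$ and $T\le L\eps^{-2}$, and set
\[
\varrho=\eps^2+\int_0^T\norm{\cQ(\Vl,\Vl)}_{H^4}\dd t.
\]
If $\eps+\jb T^{3/4}\varrho$ is small enough in terms of $L$, then $V$ exists on $[0,T]$, and $R=V-\Vl$ satisfies
\[
\sup_{[0,T]}\norm R_{H^4}\lesssim_L\varrho,\qquad\int_0^T\norm R_{Z^1}\dd t\lesssim_L\eps+\jb T^{\frac34}\varrho.
\]
\end{proposition}

\begin{proof}
We have $\norm{V_0}_{H^6}\lesssim\eps$, and \eqref{eq:Lr} gives $\norm{\Vl}_{Z^5}\lesssim\eps\jb t^{-1/2}$. Suppose that $\int_0^{T'}\norm R_{Z^1}\dd t\le1$ for some $T'\le T$. Then $A:=\norm{\Vl}_{Z^5}+\norm R_{Z^1}$ satisfies $\int_0^{T'}A\dd t\lesssim_L1$. The equation for $R$ is
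\[
(\de_t-\cL)R=Q=\cQ(\Vl,R)+\cQ(R,R)+\cQ(R,\Vl)+\cQ(\Vl,\Vl).
\]
We perform the $H^4$ energy estimate. In the first two terms we integrate by parts, and in the first and third we place all derivatives of $\Vl$ in $L^\infty$. Estimating $Q$ in $H^3$ in the same way, we obtain
\[
\Big|\ddt\norm R_{H^4}\Big|+\norm Q_{H^3}\lesssim A\norm R_{H^4}+\norm{\cQ(\Vl,\Vl)}_{H^4}.
\]
By \eqref{eq:slave} and \eqref{eq:b1}, $\norm{R(0)}_{H^4}\lesssim\eps^2$. Gr\"onwall's lemma gives $\norm R_{H^4}\lesssim_L\varrho$, and then $\norm Q_{L^1(0,T';H^3)}\lesssim_L\varrho$. Since $\Pi R(0)=0$, \eqref{eq:Str2} and H\"older's inequality yield
\[
\int_0^{T'}\norm{\Pi R}_{Z^1}\dd t\lesssim_LT^{\frac34}\varrho.
\]
The remaining component is $\Pi_0R=\cR(V,V)$, and by \eqref{eq:b1}
\[
\norm{\Pi_0R}_{Z^1}\lesssim\norm{\cR(V,V)}_{H^3}\lesssim_L(\eps+\varrho)A.
\]
Thus $\int_0^{T'}\norm R_{Z^1}\dd t\lesssim_L\eps+\jb T^{3/4}\varrho$, which improves the bootstrap assumption. By continuity and \eqref{eq:BKM} we can take $T'=T$.
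\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
By \eqref{eq:Lr} with $r=4$,
\[
\norm{\cQ(\Vl,\Vl)}_{H^4}\lesssim\norm{\Vl}_{W^{5,4}}^2\lesssim\eps^2\jb t^{-\frac34}.
\]
For $T=c_0\eps^{-2}$ this gives $\jb T^{3/4}\varrho\lesssim\eps^2+c_0$. Proposition~\ref{prop:approx} applies with $L=1$, and shows that $\int_0^T\norm{\nabla V}_{L^\infty}\dd t\lesssim\sqrt{c_0}+\eps$. For small $c_0$ and $\eps_0$, \eqref{eq:BKM} gives \eqref{eq:stab}.
\end{proof}

\section{Bootstrap in the non-resonant regime}\label{sec:NR}

In this section $\delta_*:=2\min\{N,f\}-\max\{N,f\}>0$, and all solutions are well-prepared.

\subsection{Normal form}
We write the Laplace representation of \cite{DMX} in operator form. For $\sigma\in\{\pm1\}^3$ and $\rho\ge0$, set $\kappa=\operatorname{sign}(\sigma_1+\sigma_2+\sigma_3)$ and
\[
m_k=\e^{-\kappa\sigma_k\rho\Omega(D)}\Pi_{\sigma_k}\quad(k=1,2,3),\qquad m_3'=\e^{-\kappa\sigma_3\rho\Omega(D)}\Pi_{-\sigma_3}.
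\]
At least two of the signs $\kappa\sigma_k$ are positive, and $\Omega$ takes values between $N$ and $f$. In the notation of Appendix~\ref{app}, it follows that
\begin{equation}\label{eq:mbound}
|m_1|\,|m_2|\,(|m_3|+|m_3'|)\lesssim\jb\rho^{3n_0}\e^{-\delta_*\rho}.
\end{equation}
For a trilinear form $\cT$ we define $\cT^\sharp$, and we define a bilinear operator $\cB$, by
\begin{align*}
\cT^\sharp(V^1,V^2,V^3)&=-\I\sum_\sigma\kappa\int_0^\infty\cT(m_1V^1,m_2V^2,m_3V^3)\dd\rho,\\
\cB(V^1,V^2)&=-\I\sum_\sigma\kappa\int_0^\infty m_3'\cQ(m_1V^1,m_2V^2)\dd\rho.
\end{align*}
By \eqref{eq:mbound}, $\cT^\sharp$ and $\cB$ inherit all bounds for $\cT$ and $\cQ$ in norms on which multipliers of order zero act boundedly. In particular $\cB$ obeys the bounds stated for $\cQ$ in \eqref{eq:b1} and \eqref{eq:b3}.

We have $m_k\cL=-\I\kappa\de_\rho m_k$ and $-\cL m_3'=-\I\kappa\de_\rho m_3'$. Integrating a total derivative in $\rho$ gives
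\begin{gather}
\begin{aligned}
\cT^\sharp(\cL V^1,V^2,V^3)+\cT^\sharp(V^1,\cL V^2,V^3)&+\cT^\sharp(V^1,V^2,\cL V^3)\\
&=\cT(\Pi V^1,\Pi V^2,\Pi V^3),
\end{aligned}\label{eq:homT}\\
\cB(\cL V^1,V^2)+\cB(V^1,\cL V^2)-\cL\cB(V^1,V^2)=\Pi\cQ(\Pi V^1,\Pi V^2).\label{eq:homB}
\end{gather}

\begin{lemma}\label{lem:NF}
The unknown $Y=\Pi V-\cB(V,V)$ satisfies $Y=\Pi Y$ and
\[
(\de_t-\cL)Y=F:=\Pi\cQ(V,\Pi_0V)-\cB(Q,V)-\cB(V,Q).
\]
For $r\ge2$,
\begin{equation}\label{eq:YF}
\norm{V-Y}_{H^{r-1}}\lesssim DE_r,\qquad\norm F_{H^{r-2}}\lesssim D^2E_r.
\end{equation}
\end{lemma}

\begin{proof}
The field $\Pi_0V$ has no $U$ component, so $\cQ(\Pi V,\cdot)=\cQ(V,\cdot)$. The equation then follows from \eqref{eq:homB}. Next, $V-Y=\cR(V,V)+\cB(V,V)$ is bounded by \eqref{eq:b1}. Lemma~\ref{lem:bil} also gives
\begin{equation}\label{eq:quad}
\norm Q_{H^{r-1}}+\norm{\Pi_0V}_{H^r}\lesssim DE_r,\qquad\norm Q_{Z^1}+\norm{\nabla\Pi_0V}_{L^\infty}\lesssim D^2.
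\end{equation}
To bound $F$, apply \eqref{eq:tame} to $U\cdot\nabla\Pi_0V$ and \eqref{eq:b1} to the other two terms.
\end{proof}

\subsection{Modified energies}

\begin{proposition}\label{prop:energy}
Let $s>3$ and $\cE_s=E_s^2-2\operatorname{Re}\cT_s^\sharp(V,V,V)$. Then
\[
|\cE_s-E_s^2|\lesssim DE_s^2,\qquad|\cE_s(t)-\cE_s(0)|\lesssim\int_0^tD^2E_s^2\dd\tau.
\]
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:T}. For the second, we claim that
\begin{equation}\label{eq:claim}
\tfrac12\ddt\cE_s=\cT_s(V,V,V)-\cT_s(\Pi V,\Pi V,\Pi V)+O(D^2E_s^2).
\end{equation}
This suffices: the difference on the right equals $\cT_s(V,\Pi_0V,V)+\cT_s(V,\Pi V,\Pi_0V)$, which is $O(D^2E_s^2)$ by \eqref{eq:T} and \eqref{eq:quad}.

The proof of \eqref{eq:claim} will not use $q=0$, and its integrated form passes to limits in $C([0,t];H^s)$. We may therefore assume that $V$ is smooth. Write $X=U\cdot\nabla$ and $V^k=m_kV$. By \eqref{eq:homT} and \eqref{eq:mbound}, it is enough to show that
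\[
\cT_s(m_1Q,V^2,V^3)+\cT_s(V^1,m_2Q,V^3)+\cT_s(V^1,V^2,m_3Q)=O(D^2E_s^2)
\]
after normalizing $|m_k|=1$. Since $m_k\PP=m_k$,
\[
m_kQ=-XV^k+C^k,\qquad C^k=[X,m_k]V.
\]
By \eqref{eq:b2}, $\norm{\nabla C^k}_{L^\infty}\lesssim D^2$. Moreover
\[
\cJ_sC^k=[\cJ_s,X]V^k+[X,m_k]\cJ_sV-m_k[\cJ_s,X]V,
\]
so $\norm{C^k}_{H^s}\lesssim DE_s$ by \eqref{eq:KP} and \eqref{eq:Cal}. By \eqref{eq:T}, the terms containing $C^k$ are $O(D^2E_s^2)$.

It remains to treat $\cT_s(XV^1,V^2,V^3)+\cT_s(V^1,XV^2,V^3)+\cT_s(V^1,V^2,XV^3)$. The form $-\cT_s(V^1,V^2,V^3)$ is the sum over $i\in\{1,3\}$ of $\int[\cJ_s,g]h\cdot w\dd x$, with $g=U^1_i$, $h=\de_iV^2$ and $w=\cJ_sV^3$. We have
\[
\de_iXV^2=Xh+\de_iU\cdot\nabla V^2,\qquad\cJ_sXV^3=Xw+[\cJ_s,X]V^3.
\]
The last term of each identity contributes $O(D^2E_s^2)$, by \eqref{eq:tame} and \eqref{eq:KP}. As $X$ is antisymmetric, what is left is the integral of $w$ against
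\begin{align*}
[\cJ_s,Xg]h+[\cJ_s,g]Xh-X[\cJ_s,g]h&=[[\cJ_s,X],g]h\\
&=\sum_{l\in\{1,3\}}\Big([\cJ_s,U_l](h\,\de_lg)+[[\cJ_s,U_l],g]\de_lh\Big).
\end{align*}
Here $Xg$ denotes the function $U\cdot\nabla g$, and the first equality is the Jacobi identity. By \eqref{eq:tame}, \eqref{eq:KP} and Lemma~\ref{lem:double}, this expression is $O(D^2E_s)$ in $L^2$.
\end{proof}

We control $SV$ through an estimate for differences of solutions, in the norm
\[
\norm W_{\cS_T}:=\sup_{[0,T]}\norm W_{L^2}+\sup_{j\in\ZZ}2^{-j}\jb{2^j}^{-2}\norm{\Dj W}_{L^4(0,T;L^\infty)}.
\]

\begin{proposition}\label{prop:diff}
Let $V,V'\in C([0,T];H^4)$ be solutions such that $\tilde D=\norm V_{Z^2}+\norm{V'}_{Z^2}$ is small enough on $[0,T]$, in terms of $N$ and $f$. Then $W=V'-V$ satisfies
\[
\norm W_{\cS_T}\lesssim\norm{W(0)}_{L^2}\exp\Big(C\int_0^T\tilde D^2\dd t\Big).
\]
\end{proposition}

\begin{proof}
Primes denote quantities associated with $V'$. We have
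\[
(\de_t-\cL)W=Q'-Q=\cQ(V,W)+\cQ(W,V'),\qquad\Pi_0W=\cR(V,W)+\cR(W,V').
\]
Lemma~\ref{lem:bil} gives
\begin{equation}\label{eq:diffquad}
\norm{\Pi_0W}_{L^2}+\norm{Q'-Q}_{H^{-1}}\lesssim\tilde D\norm W_{L^2}.
\end{equation}
Let $\cT(V^1,V^2,V^3)=-\int(U^1\cdot\nabla V^2)\cdot V^3\dd x$. By \eqref{eq:diffquad} and \eqref{eq:quad},
\[
\tfrac12\ddt\norm W_{L^2}^2=\cT(W,V',W)=\cT(\Pi W,\Pi V',\Pi W)+O(\tilde D^2\norm W_{L^2}^2).
\]
Since $U$ is divergence free, we may differentiate $\cT(m_1W,m_2V',m_3W)$ in time by applying $\de_t+X$ to each factor of the integrand. We find
\begin{align*}
(\de_t+X)m_kW-m_k\cL W&=[X,m_k]W+m_k\cQ(W,V'),\\
(\de_t+X)\nabla m_2V'-\nabla m_2\cL V'&=\nabla m_2Q'+X\nabla m_2V'.
\end{align*}
The first right-hand side is $O(|m_k|\tilde D\norm W_{L^2})$ in $L^2$, by \eqref{eq:Cal} and \eqref{eq:b4}. The second is $O(|m_2|\tilde D^2)$ in $L^\infty$. By \eqref{eq:homT}, the quantity $\norm W_{L^2}^2-2\operatorname{Re}\cT^\sharp(W,V',W)$ therefore has derivative $O(\tilde D^2\norm W_{L^2}^2)$. It is comparable to $\norm W_{L^2}^2$, so Gr\"onwall's lemma gives the $L^2$ bound.

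Next,
\begin{multline*}
F'-F=\Pi\cQ(W,\Pi_0V')+\Pi\cQ(V,\Pi_0W)\\
-\cB(Q'-Q,V')-\cB(V',Q'-Q)-\cB(Q,W)-\cB(W,Q).
\end{multline*}
We use \eqref{eq:b4} for the first term and \eqref{eq:b3} for the others, as well as for $\cB(V',V')-\cB(V,V)$. With \eqref{eq:quad} and \eqref{eq:diffquad}, this gives
\[
\norm{F'-F}_{H^{-2}}\lesssim\tilde D^2\norm W_{L^2},\qquad\norm{W-(Y'-Y)}_{H^{-1}}\lesssim\tilde D\norm W_{L^2}.
\]
Apply \eqref{eq:Str} and Duhamel's formula to $Y'-Y$, and Bernstein's inequality to $W-(Y'-Y)$. Since $\norm{\tilde D}_{L^4}\le1+\int_0^T\tilde D^2\dd t$, we obtain
\[
\norm W_{\cS_T}\lesssim\Big(1+\int_0^T\tilde D^2\dd t\Big)\sup_{[0,T]}\norm W_{L^2}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:S}
If $V\in C([0,T];H^4)$, $SV_0\in L^2$ and $D$ is small enough on $[0,T]$, then
\[
\norm V_{\cS_T}+\norm{SV}_{\cS_T}\lesssim\big(\norm{V_0}_{L^2}+\norm{SV_0}_{L^2}\big)\exp\Big(C\int_0^TD^2\dd t\Big).
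\]
\end{corollary}

\begin{proof}
For the first term take $V'=0$. For the second take $V'=V_\lambda$ from \eqref{eq:scaling}, with $1<\lambda\le2$. Then $\tilde D\lesssim D$ and $\norm{W(0)}_{L^2}\lesssim(\lambda-1)\norm{SV_0-V_0}_{L^2}$. As $\lambda\to1$, the quotient $(V_\lambda-V)/(\lambda-1)$ converges to $SV-V$ as a tempered distribution, at each time. We conclude by Fatou's lemma.
\end{proof}

\subsection{Data without localization}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $T\le c_0\eps^{-4}$. Assume that $E_s^2\le2\eps^2$ on $[0,T]$ and that $\norm D_{L^4(0,T)}\le K\eps$. Then $D\lesssim\eps$ and $\int_0^TD^2\dd t\le K^2\sqrt{c_0}$, so Proposition~\ref{prop:energy} gives
\[
E_s^2\le(1+C\eps+CK^2\sqrt{c_0})\,\eps^2.
\]
By \eqref{eq:YF}, $\norm{V-Y}_{Z^2}\lesssim\eps D$, hence $D\le2\norm Y_{Z^2}$. Since $s-2>3$, \eqref{eq:Str2} and \eqref{eq:YF} give
\[
\norm D_{L^4(0,T)}\le C_1(1+K^2\sqrt{c_0})\,\eps
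\]
with $C_1$ independent of $K$. Choose $K=4C_1$, and then $c_0$ and $\eps_0$ small. The two assumptions improve to $E_s^2\le\frac32\eps^2$ and $\norm D_{L^4(0,T)}\le\frac12K\eps$, and the theorem follows by continuity.
\end{proof}

\subsection{Localized data}
We now assume the hypotheses of Theorem~\ref{thm:global}. Set
\[
\norm g_\cX=\sup_{j\in\ZZ}\jb{2^j}^5\norm{\Dj g}_{L^1},\qquad\cN=\norm{U\cdot\nabla V}_{L^{p'}}+\norm{J(\Theta_1,\Theta_3)}_{L^{p'}}.
\]

\begin{lemma}\label{lem:FX}
We have $\norm{Y(0)}_\cX\lesssim\eps$. For every $\Lambda\ge1$,
\[
\norm F_\cX\lesssim\Lambda^6\norm V_{L^p}\,\cN+\Lambda^{7-s}DE_s^2.
\]
\end{lemma}

\begin{proof}
By the divergence form of $\cQ$, H\"older's inequality and \eqref{eq:prodZ},
\[
\norm{\Dj\cQ(V,W)}_{L^1}\lesssim2^j\min\big\{\norm V_{L^p}\norm W_{L^{p'}},\ \norm V_{L^{p'}}\norm W_{L^p},\ \jb{2^j}^{1-s}\norm V_{H^{s-1}}\norm W_{H^{s-1}}\big\}.
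\]
The same holds for $\cB$. The third bound and $\norm{\Pi V_0}_\cX\lesssim\norm{V_0}_{W^{5,1}}$ give the claim on $Y(0)$. With \eqref{eq:quad}, the third bound also handles the blocks of $F$ with $2^j>\Lambda$. For $2^j\le\Lambda$ we use the first two bounds, together with $\norm Q_{L^{p'}}\lesssim\cN$ and
\[
\norm{U\cdot\nabla\Pi_0V}_{L^1}\le\norm V_{L^p}\norm{\nabla\Pi_0V}_{L^{p'}}\lesssim\norm V_{L^p}\,\cN,
\]
which follows from \eqref{eq:slave}.
\end{proof}

Let $\gamma=0.76$ and $\cM(T)=\norm{\jb t^\gamma F}_{L^4(0,T;\cX)}$. By the lemma, $\cM$ is finite and continuous on $[0,T^*)$, and $\cM(0)=0$.

\begin{proposition}\label{prop:boot}
Let $\eps$ be small enough. If
\begin{equation}\label{eq:boot}
D(t)\le\eps^{\frac12}\jb t^{-\frac12}\quad\text{on }[0,T],\qquad\cM(T)\le\eps^2,
\end{equation}
then $\cM(T)\lesssim\eps^3$, and on $[0,T]$ we have $D(t)\lesssim\eps\jb t^{-1/2}$ and $E_{s-1}\le\sqrt{3/2}\,\eps$. The constants do not depend on $T$.
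\end{proposition}

\begin{proof}
\emph{Step 1: slow growth.} We have $\int_0^tD^2\dd\tau\le\eps\log\jb t$. Proposition~\ref{prop:energy} and Corollary~\ref{cor:S} give, with $\delta=C\eps$,
\begin{equation}\label{eq:slow}
E_s(t)+\norm V_{\cS_t}+\norm{SV}_{\cS_t}\lesssim\eps\jb t^\delta.
\end{equation}

\emph{Step 2: the uniform bound.} Let $P(t)=\e^{-t\cL}V(t)$, and let $t_1\le t_2\le T$ with $\jb{t_2}\le2\jb{t_1}$. Bernstein's inequality gives $\norm F_{L^2}\lesssim\norm F_\cX$. By Lemma~\ref{lem:NF}, \eqref{eq:boot} and \eqref{eq:slow},
\begin{align*}
\norm{P(t_2)-P(t_1)}_{L^2}&\le\int_{t_1}^{t_2}\norm F_{L^2}\dd t+2\sup_{[t_1,t_2]}\norm{V-Y}_{L^2}\\
&\lesssim\eps^2\jb{t_1}^{\frac34-\gamma}+\eps^{\frac32}\jb{t_1}^{\delta-\frac12}\lesssim\eps^{\frac32}\jb{t_1}^{-\frac1{100}}.
\end{align*}
Interpolating with \eqref{eq:slow}, we get
\begin{equation}\label{eq:cauchy}
\norm{P(t_2)-P(t_1)}_{H^{s-1}}\lesssim\eps^{1+\frac1{2s}}\jb{t_1}^{\delta-\frac1{100s}}.
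\end{equation}
For $\delta\le\frac1{200s}$ this is summable over dyadic intervals. Hence $E_{s-1}\le\eps+C\eps^{1+1/(2s)}\le\sqrt{3/2}\,\eps$.

\emph{Step 3: decay.} For $0\le\alpha\le\frac12$ we have $\frac43\alpha<1<\frac43\gamma$, so
\[
\int_0^t\jb{t-\tau}^{-\alpha}\norm F_\cX\dd\tau\le\cM(T)\Big(\int_0^t\jb{t-\tau}^{-\frac43\alpha}\jb\tau^{-\frac43\gamma}\dd\tau\Big)^{\frac34}\lesssim\eps^2\jb t^{-\alpha}.
\]
We apply \eqref{eq:M} and \eqref{eq:Lr}, with $r=p$ and $r=\infty$, to Duhamel's formula for $Y$. The powers of $2^j$ in these estimates have exponents in $[1,2]$. Therefore
\begin{equation}\label{eq:decay}
\sum_j\jb{2^j}^2\Big(\norm{\Dj g}_{L^\infty}+\norm{\Dj g}_M+\jb t^{-\frac1{2p}}\norm{\Dj g}_{L^p}\Big)\lesssim\eps\jb t^{-\frac12}
\end{equation}
for $g=Y(t)$. For $g=V-Y$ the left-hand side is $\lesssim\norm{V-Y}_{H^4}\lesssim\eps D$, by Bernstein's inequality, \eqref{eq:bernM}, \eqref{eq:YF} and Step 2. Absorbing this term gives $D\lesssim\eps\jb t^{-1/2}$. It follows that \eqref{eq:decay} also holds for $g=V(t)$.

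\emph{Step 4: the null structure.} Fix a dyadic number $\tau\ge1$, and set
\[
I=\{t\in[0,T]:\tau\le\jb t\le2\tau\},\qquad\Lambda=\tau^{\frac1{125}},\qquad V^\flat=\sum_{\tau^{-2}\le2^j\le\Lambda}\Dj V.
\]
Let $\frac1r=\frac12-\frac1p$, so that $\frac1{p'}=\frac12+\frac1r$. Since $s\ge100$, Bernstein's inequality gives on $I$
\[
\norm{V-V^\flat}_{W^{1,r}}\lesssim(\tau^{-4/p}+\Lambda^{2-s})E_s\lesssim\eps\tau^{\delta-\frac34}.
\]
Replacing $V$ by $V^\flat$ in $\cN$ thus costs $O(\eps^2\tau^{\delta-3/4})$. Let $\psi^\flat=\Delta^{-1}\nabla^\perp\cdot U^\flat$. Then $U^\flat=\nabla^\perp\psi^\flat$ and $U^\flat\cdot\nabla V^\flat=J(\psi^\flat,V^\flat)$. By \eqref{eq:null},
\[
\cN\lesssim\big(\norm{SV^\flat}_{L^\infty}+\norm{S\psi^\flat}_{L^\infty}\big)\big(\norm{V^\flat}_M+\norm{\nabla V^\flat}_M\big)+\eps^2\tau^{\delta-\frac34}.
\]
The second factor is $O(\eps\tau^{-1/2})$ by \eqref{eq:decay}. For the first we use, on each block, the identity $Sa(D)=a(D)S-(\xi\cdot\nabla_\xi a)(D)$. The symbols that produce the $j$-th blocks of $V^\flat$ and $\psi^\flat$ have sizes $1$ and $2^{-j}$. Hence \eqref{eq:slow} gives
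\[
\norm{SV^\flat}_{L^4(I;L^\infty)}+\norm{S\psi^\flat}_{L^4(I;L^\infty)}\lesssim\eps\tau^\delta\sum_{\tau^{-2}\le2^j\le\Lambda}\jb{2^j}^3\lesssim\eps\tau^\delta(\Lambda^3+\log\tau)\lesssim\eps\tau^\delta\Lambda^3.
\]
Thus $\norm\cN_{L^4(I)}\lesssim\eps^2\Lambda^3\tau^{\delta-1/2}$. We insert this, \eqref{eq:slow} and \eqref{eq:decay} into Lemma~\ref{lem:FX}:
\[
\norm F_{L^4(I;\cX)}\lesssim\eps^3\tau^{2\delta}\big(\Lambda^9\tau^{-1+\frac1{2p}}+\Lambda^{7-s}\tau^{-\frac14}\big)\lesssim\eps^3\tau^{2\delta-0.768}.
\]
Here we used $\frac9{125}-1+\frac4{25}=-0.768$ and $\Lambda^{7-s}\le\tau^{-0.744}$. For $\delta\le10^{-3}$ we can multiply by $\tau^\gamma$ and sum over dyadic $\tau$, which gives $\cM(T)\lesssim\eps^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Proposition~\ref{prop:boot} and continuity, \eqref{eq:boot} holds for all $T<T^*$. Then \eqref{eq:BKM} forces $T^*=\infty$, and \eqref{eq:main1} follows. We now know that $\int_0^tD^2\dd\tau\lesssim\eps^2\log\jb t$, so Proposition~\ref{prop:energy} and Corollary~\ref{cor:S} give \eqref{eq:main2}. By \eqref{eq:cauchy}, $\e^{-t\cL}V(t)$ converges in $H^{s-1}$, which is the scattering statement.
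\end{proof}

\section{Growth in the resonant regime}\label{sec:growth}

This section proves Theorem~\ref{thm:growth}. Exchanging the two coordinates in \eqref{eq:UT} exchanges $N$ and $f$, so we may assume $N>2f$. There is then a unit vector $v=(v_1,v_3)$ with $|Gv|=N/2$, and necessarily $v_1v_3\ne0$. Define $k$ by $k^\perp=v$, so that $\Omega(k)=N/2$. Fix $L\ge1$ and let $T=L\eps^{-2}$. All data below have $\Theta(0)=0$ and are therefore well-prepared.

\subsection{The primary wave}
Choose $\psi_0$ such that $\hat\psi_0\in C_c^\infty(\{\xi_1\ne0\})$ is even, nonnegative, and positive at $(1,0)$. Normalize it so that the left-hand side of \eqref{eq:growthdata} equals $\eps/2$ for the datum $(\eps\nabla^\perp\psi_0,0)$. Let $\bar V=(\bar U,\bar\Theta)$ be the solution with this datum. Its linear approximation is
\[
\Vl=(\nabla^\perp\de_t\chi,\,-G\nabla^\perp\chi),\qquad\chi=\eps\,\Omega(D)^{-1}\sin(t\Omega(D))\psi_0.
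\]
The derivatives of $U^{\mathrm{lin}}\cdot\nabla\Vl$ are sums of terms $J(g_1,g_2)$, where each $g_i$ has the form $\eps\e^{\pm\I t\Omega(D)}g$ with $\hat g\in C_c^\infty(\R^2\setminus\{0\})$. Since $\Omega$ is homogeneous of degree zero, $Sg_i$ and $\nabla g_i$ have the same form. By \eqref{eq:null},
\[
|J(g_1,g_2)|\lesssim\jb x^{-1}\big(|Sg_1|+|\nabla g_1|\big)\big(|Sg_2|+|\nabla g_2|\big).
\]
We place the three factors in $L^4$, $L^4$ and $L^\infty$. By \eqref{eq:Lr}, $\norm{\cQ(\Vl,\Vl)}_{H^4}\lesssim\eps^2\jb t^{-7/8}$. Thus $\varrho\lesssim_L\eps^{7/4}$ in Proposition~\ref{prop:approx}. For small $\eps$, the solution $\bar V$ exists on $[0,T]$, belongs to every $H^r$, and
\begin{equation}\label{eq:bg}
\sup_{[0,T]}\norm{\bar V}_{H^4}\lesssim_L\eps,\qquad\int_0^T\norm{\nabla(\bar V-\Vl)}_{L^\infty}\dd t\lesssim_L\eps^{\frac14}.
\end{equation}
By uniqueness and \eqref{eq:scaling} with $\lambda=-1$, $\bar V$ is odd in $x$. In particular $\bar U(t,0)=0$.

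\subsection{The amplitude equation}
Set $\Dt=\de_t+\bar U\cdot\nabla$, $\bar\Psi=x+G^{-1}\bar\Theta$, $\phi=k\cdot\bar\Psi$ and $\ell=\nabla^\perp\phi$. Since $\Dt\bar\Psi=0$ and $\det\nabla\bar\Psi=1$,
\begin{equation}\label{eq:ell}
\Dt\phi=0,\qquad\Dt\ell=\ell\cdot\nabla\bar U,\qquad\ell\cdot\nabla\bar\Psi=v.
\end{equation}
By \eqref{eq:bg}, $|\ell-v|\lesssim_L\eps$. Define smooth functions $\alpha,\beta$ on $[0,T]\times\R^2$ by
\begin{equation}\label{eq:Hill}
\Dt\alpha=|\ell|^{-2}\beta,\qquad\Dt\beta=-(G^2v\cdot\ell)\,\alpha,\qquad(\alpha,\beta)|_{t=0}=(0,1).
\end{equation}

\begin{lemma}\label{lem:Hill}
There is $c>0$, independent of $L$, such that $|\frac N2\alpha+\I\beta|(T,0)>\frac13\e^{c\sqrt L}$ whenever $\eps$ is small enough in terms of $L$.
\end{lemma}

\begin{proof}
In polar coordinates, $\de_i\de_j\chi(t,0)=\eps\int a_{ij}(\theta)\sin(t\Omega(\theta))\dd\theta$ with smooth $\pi$-periodic $a_{ij}$. On their supports the only critical points of $\Omega$ are $0$ and $\pi$. There $\Omega=N$ and $\Omega''<0$, and $a_{ij}\ne0$ exactly when $i=j=1$. The linear part of $\ell-v$ is $\nabla^\perp(v\cdot\nabla\chi)$. Stationary phase and \eqref{eq:bg} therefore give, for $t\ge1$,
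\[
\ell(t,0)=v+(0,h(t))+\eta(t),\qquad h(t)=c_1\eps t^{-\frac12}\sin(Nt-\tfrac\pi4),\qquad\int_1^T|\eta|\dd t\lesssim_L\eps^{\frac14},
\]
with a real constant $c_1\ne0$. Up to errors $O(h^2+|\eta|)$, at $x=0$ we have
\[
|\ell|^{-2}=1-2v_3h,\qquad G^2v\cdot\ell=\tfrac{N^2}4(1+4v_3h).
\]
Hence $z(t)=\e^{\I Nt/2}(\frac N2\alpha+\I\beta)(t,0)$ satisfies $z(1)=\I+O_L(\eps)$ and
\[
\dot z=-\tfrac\I2Nv_3h\,\big(z+3\e^{\I Nt}\bar z\big)+O\big((h^2+|\eta|)|z|\big).
\]
The mean of $\sin(Nt-\frac\pi4)\e^{\I Nt}$ is $\frac\I2\e^{\I\pi/4}$. So the main term equals $\eps t^{-1/2}(\Gamma+\dot A(t))z$, where $A(t)$ is a periodic family of real-linear maps and
\[
\Gamma z=c_2\e^{\I\pi/4}\bar z,\qquad c_2=\tfrac34Nv_3c_1\ne0.
\]
The function $w=z-\eps t^{-1/2}A(t)z$ then solves
\[
\dot w=\eps t^{-\frac12}\Gamma w+O\big((\eps^2t^{-1}+\eps t^{-\frac32}+|\eta|)|w|\big).
\]
As $\eps\to0$, the coefficient in the error has integral $o(1)$ over $[1,T]$, while $\int_1^T\eps t^{-1/2}\dd t\to2\sqrt L$. By Gr\"onwall's lemma, $z(T)\to\e^{2\sqrt L\,\Gamma}\I$.

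The map $\Gamma$ has orthonormal eigenvectors $\e^{\I\pi/8}$ and $\I\e^{\I\pi/8}$, with eigenvalues $c_2$ and $-c_2$. The component of $\I$ along each of them is at least $\sin\frac\pi8>\frac13$. The lemma follows with $c=2|c_2|$.
\end{proof}

\subsection{The secondary wave}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Fix $\eps$ so small that Lemma~\ref{lem:Hill} applies and $|\ell-v|\le\frac14$. Let $g$ solve $\Dt g=0$, with real $g(0)\in C_c^\infty$ and $\norm{g(0)}_{L^2}=\frac12$. Since the flow fixes the origin, we can choose the support so small that $|\frac N2\alpha+\I\beta|(T,\cdot)\ge\frac13\e^{c\sqrt L}$ on the support of $g(T)$. With $a=g\beta|\ell|^{-2}$, define
\[
W^\lambda=(W_U,W_\Theta)=\big(\lambda^{-1}\nabla^\perp(a\sin\lambda\phi),\ -g\alpha\,Gv\cos\lambda\phi\big).
\]
We let $\lambda\to\infty$ with everything else fixed. Error terms are measured in $L^\infty(0,T;L^2)$.

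We have $W_U=a\ell\cos\lambda\phi+\lambda^{-1}\nabla^\perp a\,\sin\lambda\phi$. By \eqref{eq:ell} and \eqref{eq:Hill},
\begin{align*}
\Dt W_\Theta+W_U\cdot\nabla\bar\Theta+GW_U&=\Dt W_\Theta+G(W_U\cdot\nabla\bar\Psi)=O(\lambda^{-1}),\\
\Dt W_U+W_U\cdot\nabla\bar U-GW_\Theta&=\big[\Dt(a\ell)+a\Dt\ell+g\alpha G^2v\big]\cos\lambda\phi+O(\lambda^{-1}).
\end{align*}
The scalar product of the bracket with $\ell$ is $\Dt(a|\ell|^2)+g\alpha\,G^2v\cdot\ell=0$. The bracket therefore equals $\zeta\nabla\phi$ for a smooth compactly supported $\zeta$, and
\[
\zeta\nabla\phi\cos\lambda\phi=\nabla(\lambda^{-1}\zeta\sin\lambda\phi)+O(\lambda^{-1}).
\]
The gradient is removed by $\PP$. Since $\cQ(W^\lambda,W^\lambda)=O(\lambda)$, the field $V^{\mathrm{app}}=\bar V+\eps\lambda^{-s}W^\lambda$ solves \eqref{eq:V} up to an error $O(\lambda^{-s-1})$.

Let $V$ be the solution with datum
\[
V_0=V^{\mathrm{app}}(0)=\Big(\eps\nabla^\perp\big(\psi_0+\lambda^{-s-1}g(0)\sin(\lambda k\cdot x)\big),\,0\Big).
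\]
The $H^s$ norm of $V_0-\bar V(0)$ tends to $\eps/(2\sqrt2)$. Its other two norms in \eqref{eq:growthdata} tend to zero, because $s>8$. So \eqref{eq:growthdata} holds for large $\lambda$. Also $V_0\to\bar V(0)$ in $H^4$, so $V$ exists on $[0,T]$ for large $\lambda$. As $\nabla V^{\mathrm{app}}$ is bounded uniformly in $\lambda$, the $L^2$ energy estimate gives $V-V^{\mathrm{app}}=O(\lambda^{-s-1})$.

Let $P_\lambda$ be the projection onto frequencies $|\xi|\ge\lambda/2$. Then $\lambda^s\norm{P_\lambda\bar V(T)}_{L^2}\to0$. Since $|\nabla\phi|\ge\frac34$, non-stationary phase gives $\norm{(1-P_\lambda)W^\lambda(T)}_{L^2}\to0$. From $\norm{V}_{H^s}\ge(\lambda/2)^s\norm{P_\lambda V}_{L^2}$ we conclude that
\begin{align*}
\liminf_{\lambda\to\infty}\norm{V(T)}_{H^s}^2&\ge4^{-s}\eps^2\lim_{\lambda\to\infty}\norm{W^\lambda(T)}_{L^2}^2\\
&=\frac{4^{-s}\eps^2}2\int g^2\Big(\frac{\beta^2}{|\ell|^2}+\frac{N^2\alpha^2}4\Big)(T,x)\dd x\gtrsim\eps^2\e^{2c\sqrt L}.
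\end{align*}
The last constant depends only on $s$. Taking $\lambda$ large completes the proof.
\end{proof}

\appendix
\section{Product and commutator estimates}\label{app}

A \emph{multiplier of order zero} is an operator $m=m(D)$ whose symbol, possibly matrix valued, is smooth on $\R^2\setminus\{0\}$ and homogeneous of degree zero. We write $|m|$ for the $C^{n_0}$ norm of the symbol on the unit circle, where $n_0$ is a large fixed integer. The kernel of $m\tilde\varphi(2^{-j}D)$ has $L^1$ norm $\lesssim|m|$. Hence $m$ has norm $\lesssim|m|$ on $Z^r$, on $\cX$, and on each dyadic block in $L^1$, $L^\infty$ or $M$. The same holds on $H^r$, and on $L^r$ for $1<r<\infty$ by Mikhlin's theorem.

We use three classical estimates, valid for $r\ge0$ and $s\ge1$:
\begin{align}
\norm{gh}_{H^r}&\lesssim\norm g_{L^\infty}\norm h_{H^r}+\norm g_{H^r}\norm h_{L^\infty},\label{eq:tame}\\
\norm{[\cJ_s,g]h}_{L^2}&\lesssim\norm{\nabla g}_{L^\infty}\norm h_{H^{s-1}}+\norm g_{H^s}\norm h_{L^\infty},\label{eq:KP}\\
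\norm{[m,g]\nabla h}_{L^2}&\lesssim|m|\,\norm{\nabla g}_{L^\infty}\norm h_{L^2}.\label{eq:Cal}
\end{align}
The first two are in \cite{KP}, and the third is Calder\'on's commutator theorem \cite{Calderon}. For $r\ge1$ we also have
\begin{equation}\label{eq:prodZ}
\norm{\nabla(gh)}_{Z^{r-1}}\lesssim\norm g_{Z^r}\norm h_{Z^r},\qquad\norm{\Dj(gh)}_{L^1}\lesssim\jb{2^j}^{-r}\norm g_{H^r}\norm h_{H^r}.
\end{equation}
Indeed, one of the two factors in $\Dj(gh)$ must have frequency $\gtrsim2^j$. Therefore
\[
\norm{\Dj(gh)}_{L^\infty}\lesssim\sum_{k\ge j-3}\big(\norm{\dot\Delta_kg}_{L^\infty}\norm h_{L^\infty}+\norm g_{L^\infty}\norm{\dot\Delta_kh}_{L^\infty}\big),
\]
and summing against $2^j\jb{2^j}^{r-1}$ gives the first bound. The second follows in the same way from the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:double}
For $s>2$,
\begin{multline*}
\norm{[[\cJ_s,g_1],g_2]h}_{L^2}\lesssim\norm{\nabla g_1}_{L^\infty}\norm{\nabla g_2}_{L^\infty}\norm h_{H^{s-2}}\\
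+\big(\norm{g_1}_{H^s}\norm{\nabla g_2}_{L^\infty}+\norm{\nabla g_1}_{L^\infty}\norm{g_2}_{H^s}\big)\norm h_{L^\infty}.
\end{multline*}
\end{lemma}

\begin{proof}
Suppose first that $g_1,g_2,h$ have frequencies $\lesssim2^k$, where $k\ge0$. We can then truncate the symbol of $\cJ_s$ smoothly at frequency $C2^k$. The resulting kernel $H_k$ satisfies
\[
\int|y|^2|H_k(y)|\dd y\lesssim\sum_{0\le j\le k}2^{j(s-2)}\lesssim2^{k(s-2)},
\]
and
\[
[[\cJ_s,g_1],g_2]h(x)=\int H_k(y)\big(g_1(x-y)-g_1(x)\big)\big(g_2(x-y)-g_2(x)\big)h(x-y)\dd y.
\]
The $L^2$ norm is thus at most $C2^{k(s-2)}$ times the product of the norms of $\nabla g_1$, $\nabla g_2$ and $h$, with any one of them taken in $L^2$ and the others in $L^\infty$.

In general, let $\Delta_k$, $k\ge0$, be the inhomogeneous Littlewood--Paley blocks. By trilinearity, the commutator is the sum over $k$ of its values on the triples
\[
(\Delta_{\le k-5}g_1,\Delta_{\le k-5}g_2,\Delta_kh),\quad(\Delta_kg_1,\Delta_{\le k}g_2,\Delta_{\le k+4}h),\quad(\Delta_{\le k-1}g_1,\Delta_kg_2,\Delta_{\le k+4}h).
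\]
In each triple we place the single block in $L^2$. The outputs of the first family have frequency $\sim2^k$, so they are almost orthogonal and give the first term. The other two families are summed using $\sum_k2^{k(s-1)}\norm{\Delta_kg_i}_{L^2}\lesssim\norm{g_i}_{H^s}$.
\end{proof}

\end{document}
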